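\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumerate}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cP}{\mathcal{P}}

\begin{document}
\title{Lagrangian coordinates for Einstein dust\\ beyond shell crossing}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Einstein-dust equations govern a self-gravitating fluid without pressure. Their spherically symmetric solutions break down when neighboring layers of dust collide, and it is a long-standing problem to continue the spacetime through these shell crossings. We will show that all regular spherically symmetric data without trapped or antitrapped spheres have a unique global entropy solution. Its metric is locally Lipschitz away from the center, it contains the classical development, and every ingoing light ray continues until the area radius vanishes. The proof builds a sticky trajectory map in Lagrangian coordinates.
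\end{abstract}

\section{Introduction}
This paper concerns the {\it Einstein-dust equations}
\begin{equation}\label{ED}
G(g)=8\pi\rho\,u\otimes u,\qquad g(u,u)=-1,\qquad \rho\ge0
\end{equation}
in spherical symmetry. Here $g$ is a Lorentzian metric with Einstein tensor $G(g)$, and $\rho$ and $u$ are the density and four-velocity of the dust. The smooth solutions are the Lema\^itre--Tolman--Bondi spacetimes. They may become singular where the area radius $r$ vanishes. They may also end at a {\it shell crossing}, where one layer of dust overtakes another and the curvature blows up although $r>0$. Such singularities can be visible from infinity \cite{YSM}. They have long been expected to be removable by passing to weak solutions.

We will label each ingoing radial light ray by the distance $t$ from the center at which it leaves the initial surface $\Sigma$, and use an affine parameter $x\le0$ along the ray. Then
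\begin{equation}\label{metric}
g=-A\,dt^2+2\,dt\,dx+r^2\sigma,
\end{equation}
where $\sigma$ is the round metric on $S^2$, $\Sigma=\{x=0\}$ and $A|_\Sigma=-1$. The vector $-\partial_x$ points to the future. We write
$$
p=r_x,\qquad q=2r_t+Ap,\qquad a=\tfrac12A_x,\qquad m=\tfrac r2(1-pq).
$$
Thus $-p$ and $q$ measure the ingoing and outgoing null expansions, and $m$ is the Misner--Sharp mass. We describe the dust by its coordinate velocity $v$ and a density $e$, with
$$
z=A-2v>0,\qquad u=z^{-1/2}(\partial_t+v\partial_x),\qquad \rho=\frac{ze}{4\pi r}.
$$
The curvature of a locally Lipschitz metric is a well defined distribution \cite{GT}. As shown in the appendix, \eqref{ED} holds in the sense of distributions exactly when
\begin{equation}\label{sys}
\begin{aligned}
p_x&=-e, & p_t&=\frac m{r^2}-ap+ve,\\
q_x&=\frac{2m}{r^2}-ze,\qquad & q_t&=aq-\frac{mA}{r^2}+vze,\qquad ra_x=-q_x.
\end{aligned}
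\end{equation}

\begin{defn}\label{datadef}
{\it Regular data} are locally Lipschitz functions $r_0,p_0,q_0,a_0,z_0$ and a locally bounded measurable $\beta\ge0$ on $[0,\infty)$ such that $p_0,q_0,z_0>0$, $r_0(0)=0$, $p_0(0)=q_0(0)=z_0(0)=1$ and
\begin{equation}\label{constraints}
2r_0'=p_0+q_0,\qquad p_0'=\frac{m_0}{r_0^2}-a_0p_0-\beta p_0,\qquad q_0'=\frac{m_0}{r_0^2}+a_0q_0-\beta z_0p_0.
\end{equation}
Here $m_0=\frac12r_0(1-p_0q_0)$.
\end{defn}

These are the constraint equations for the metric $dt^2+r_0^2\sigma$, the second fundamental form $a_0dt^2+r_0(r_0'-p_0)\sigma$, and dust with radial velocity $(1-z_0)/(1+z_0)$ and density $\rho_0$ given by $\beta p_0=2\pi r_0\rho_0(1+1/z_0)$. The inequalities $p_0,q_0>0$ say that no sphere of $\Sigma$ is trapped or antitrapped, even marginally. All smooth, complete, spherically symmetric data on $\R^3$ with this property are regular. There is no restriction on size, and vacuum regions are allowed.

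\begin{defn}\label{soldef}
Let $\cU$ be a relatively open subset of $\{t>0,\ x\le0\}$ whose slices $\{x:(t,x)\in\cU\}$ are intervals containing $0$. A {\it weak solution} on $\cU$ consists of locally Lipschitz functions $A$ and $r>0$, a Radon measure $e\ge0$ on the interior of $\cU$, and a Borel function $v$ with the following properties.
\begin{enumerate}[(i)]
\item $z>0$, both $z$ and $1/z$ are locally bounded, and \eqref{sys} holds in distributions.
\item $r=r_0$ and $A=-1$ on $\Sigma$, and $(p,q,a,z)$ is continuous at each point of $\Sigma$ with value $(p_0,q_0,a_0,z_0)$.
\end{enumerate}
It is an {\it entropy solution} if two more conditions hold.
\begin{enumerate}[(i)]
\setcounter{enumi}{2}
\item On each compact subset of $\cU$ there is a constant $C$ for which
\begin{equation}\label{entropy}
(v(t,x)-v(t,x'))(x-x')\le C(x-x')^2.
\end{equation}
\item $\cU$ is a union of past sets $\cP$ such that $\cP\cap\{r\ge\eta\}$ is compact for all $\eta>0$ and
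\begin{equation}\label{center}
r_t+vr_x\le C_{\cP}\,r\quad\text{a.e.\ in a neighborhood of }\cP.
\end{equation}
\end{enumerate}
\end{defn}

A past set is one which no past-directed causal curve in $\cU$ can leave. Condition (iii) is Oleinik's inequality, and it forbids a concentrated shell of dust to split. Condition (iv) says that all the matter in $\cU$ comes from $\Sigma$; in particular, none is emitted from $r=0$. We will see that smooth globally hyperbolic developments satisfy both conditions.

The continuation problem goes back to Papapetrou and Hamoui \cite{PH}, who treated a special case. Clarke and O'Donnell \cite{CO} proposed to change the matter model and allow several superposed streams; Bick \cite{Bick} has constructed such solutions near a caustic. Nolan \cite{Nolan} asked whether a natural extension exists and whether it is unique. He obtained weak solutions of reduced equations, but their metrics are discontinuous and they depend on how the reduction is written. Their shocks may even travel faster than light \cite{FM}. Thin shells obeying Israel's junction conditions \cite{Israel} were applied to shell crossing in \cite{FK,Tegai}. The closest work to ours is the recent paper of Smith \cite{Smith} on the formation of a thin shell at a first shell crossing. It obtains existence and uniqueness results for piecewise smooth solutions, under suitable conditions, from an ordinary differential equation for the shell. For general data, however, crossings may be degenerate and there is no bound on the number of shells which form and interact. We know of no global existence theorem for \eqref{ED} with such data, and of no uniqueness theorem without piecewise smoothness.

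Our approach comes from Hynd's treatment \cite{Hynd} of the sticky particle system on the line, which builds on work of Dermoune \cite{Dermoune}. There the velocity of a particle is a conditional expectation given its position, and an estimate on the gaps between neighbors carries this identity from finitely many particles to a continuum. We will construct a map $X(y,t)$, the position of the dust which left $\Sigma$ at $(y,0)$, that solves the weighted {\it flow equation}
\begin{equation}\label{flow}
\big(A(t,X)-2X_t\big)\,\E[E\,|\,X(t)]=\E[F\,|\,X(t)].
\end{equation}
The conditional expectations are taken in $y\in(0,t)$ with respect to Lebesgue measure. The weights $E$ and $F$ carry the two null components of the momentum, and they evolve with the metric. Our main theorems are as follows.

\begin{thm}\label{existence}
For all regular data there is an entropy solution on a set
$$
\cM=\{(t,x):t>0,\ \xi(t)<x\le0\},
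$$
with $\xi$ continuous, which has the following properties.
\begin{enumerate}[(i)]
\item $r$ extends continuously by $0$ to the curve $x=\xi(t)$.
\item $p(t,x)\ge p_0(t)$ and $0\le m(t,x)\le m_0(t)$.
\item $\cM$ is covered by the trajectories of a locally Lipschitz solution $X$ of \eqref{flow}, and $X_t=v(t,X)$ almost everywhere. Trajectories which meet stay together.
\end{enumerate}
\end{thm}

\begin{thm}\label{uniqueness}
Let $(\tilde A,\tilde r,\tilde e,\tilde v)$ be any entropy solution on a set $\cU$ with the same data. Then $\cU\subset\cM$, $(\tilde A,\tilde r,\tilde e)=(A,r,e)$ on $\cU$, and $\tilde v=v$ holds $e$ almost everywhere on $\cU$.
\end{thm}

It follows that every shell crossing is an interior point of one canonical spacetime.

\begin{cor}\label{classical}
Suppose the regular data are smooth on $\R^3$.
\begin{enumerate}[(i)]
\item The part $\{r>0\}$ of every smooth, spherically symmetric, globally hyperbolic future development embeds isometrically in $\cM\times S^2$, with $\Sigma$ fixed.
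\item A future-directed causal curve in $\cM\times S^2$ on which $t$ is bounded and $r$ does not tend to $0$ has a future endpoint in $\cM\times S^2$.
\end{enumerate}
\end{cor}

\begin{rem}
The solution includes the trapped region. We make no claim of regularity at $r=0$, where naked singularities are known to occur \cite{Chr}.
\end{rem}

After some preliminaries, we will study exact solutions made of finitely many sticky shells. We then pass to the limit to prove Theorem \ref{existence}. The last section proves Theorem \ref{uniqueness} and the corollary.

\section{Preliminaries}
\subsection{Some identities}
Set $\Phi=a+q/r$. The last equation in \eqref{sys} reads $\Phi_x=-pq/r^2$. Therefore
\begin{equation}\label{recover}
r=r|_{\Sigma}-\int_x^0p,\qquad \Phi=\Phi|_{\Sigma}+\int_x^0\frac{pq}{r^2},\qquad A=A|_{\Sigma}-2\int_x^0\Big(\Phi-\frac qr\Big).
\end{equation}
Since $q=(1-2m/r)/p$, the metric on a ray is determined by $p$ and $m$ on that ray.

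For a speed $\nu\in\R$, put $\partial_\nu=\partial_t+\nu\partial_x$ and $Z=A-2\nu$. Then \eqref{sys} gives
\begin{equation}\label{directional}
2\partial_\nu r=q-Zp,\quad \partial_\nu p=\frac m{r^2}-ap+(v-\nu)e,\quad \partial_\nu q=aq-\frac{mZ}{r^2}+(v-\nu)ze.
\end{equation}
The terms without $e$ satisfy
\begin{gather}
\frac m{r^2}-ap=-\Phi p+\frac{r-m}{r^2}=-\Phi p+\frac{1+pq}{2r},\label{psource}\\
\Big(aq-\frac{mZ}{r^2}\Big)-Z\Big(\frac m{r^2}-ap\Big)=W_Z(p,q):=\Phi(q+Zp)-\frac{q^2+Z}{r}.\label{Wdef}
\end{gather}
Note that $W_Z$ is concave in $(p,q)$ and affine in $Z$. Finally, \eqref{constraints} implies
\begin{equation}\label{m0}
m_0'=\beta w_0,\qquad w_0:=\frac{r_0p_0}2(q_0+z_0p_0)=\frac{r_0}2(1+\zeta_0)-m_0,\qquad \zeta_0:=z_0p_0^2.
\end{equation}
In particular, $m_0$ is nonnegative and nondecreasing.

\subsection{Regularity of weak solutions}\label{regsect}
In a weak solution, $r(t,\cdot)$ is concave, $p\ge p_0(t)$, and $e=e_t\,dt$ with $e_t=-p_x(t,\cdot)$. By \eqref{sys}, $p$ and $q$ are locally Lipschitz in $t$ with values in $L^1$. So $\Phi$ is locally Lipschitz by \eqref{recover}. Locally, $q-Cx$ is nonincreasing and $q-Cp+Cx$ is nondecreasing in $x$. It follows that if $p(t,\cdot)$ is continuous at $x$, then $p$ and $q$ are jointly continuous at $(t,x)$ and $r$ is differentiable there.

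The Hessian of $r$ is locally bounded above by \eqref{hess} below, so $r$ is locally semiconcave in the interior of $\cU$. We recall some standard facts about such functions \cite{CS}. A limit of supergradients, or of gradients of mollifications, at points converging to a given point is a supergradient at that point. And if $\gamma$ and $r(t,\gamma(t))$ are differentiable at $t$, then
\begin{equation}\label{chain}
\frac d{dt}r(t,\gamma(t))=\pi\cdot(1,\dot\gamma(t))
\end{equation}
for every supergradient $\pi$ of $r$ at $(t,\gamma(t))$. On $\Sigma$, the gradient of $r$ plays the role of the supergradient.

\subsection{Flow lines}\label{flowsect}
A {\it flow line} of an entropy solution is a Filippov solution of $\dot\gamma=v$, that is, a locally Lipschitz curve with $v(t,\gamma+)\le\dot\gamma\le v(t,\gamma-)$ a.e. Flow lines exist forward and backward from each point, until they reach $\Sigma$ or leave every compact set \cite{Filippov}. By \eqref{entropy}, they are unique and locally Lipschitz dependent on their starting point forward in time.

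Let $\bar v(t,x)$ be the essential upper limit of $v$ at $(t,x)$. Then $\dot\gamma\le\bar v<A/2$ a.e., so flow lines are timelike. Taking limits in \eqref{center}, we find at each point of $\cP$ a supergradient $\pi$ of $r$ with
\begin{equation}\label{super}
\pi\cdot(1,\bar v)\le C_{\cP}\,r.
\end{equation}
The second component of $\pi$ is positive, so \eqref{chain} gives $\frac d{dt}r\le C_{\cP}r$ along flow lines in $\cP$. A backward flow line therefore stays in a compact set and reaches $\Sigma$.

\section{Sticky shell trajectories}
We will now replace the dust by finitely many thin shells separated by vacuum {\it gaps}. Fix an integer $n\ge2$ and a mesh size $h\le1/n$, and let $t_i=1/n+ih$. We work on the time interval $[1/n,n]$. Set $M_0=m_0(t_0)$, and for $i\ge1$ set
\begin{equation}\label{discdata}
b_i=h^2+\int_{t_{i-1}}^{t_i}\beta,\qquad M_i=\exp(-b_i)M_{i-1}+(1-\exp(-b_i))\frac{r_0(t_i)}2(1+\zeta_0(t_i)).
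\end{equation}
Then $M_i\ge0$. Comparison with the linear equation \eqref{m0} gives $M_i=m_0(t_i)+O(h)$ on bounded time intervals.

\subsection{Basic properties}
At time $t$, the radii of the shells divide $(0,r_0(t)]$ into gaps. Each gap has a constant mass $m$ and a value $p=p(t)>0$, and in it we set $q=(1-2m/r)/p$. For a shell of radius $R$, the subscripts $-$ and $+$ denote inner and outer values. We define $e,z,b,\zeta,\mu$ for this shell by
$$
e=p_--p_+,\qquad ze=q_--q_+,\qquad b=\log\frac{p_-}{p_+},
$$
\begin{equation}\label{zeta}
\zeta=zp_-p_+=\frac{q_--q_+}{1/p_+-1/p_-},\qquad \mu=Re\sqrt z=2R\sqrt\zeta\,\sinh\frac b2.
\end{equation}
Each shell evolves by
\begin{equation}\label{ode}
2\dot R=q_+-zp_+=q_--zp_-,\qquad \dot b=\frac{R-m_-}{R^2p_-}-\frac{R-m_+}{R^2p_+}.
\end{equation}
In the outermost gap we require $\dot p=\kappa p$, where $\kappa=m_0/(r_0^2p_0)-a_0=p_0'/p_0+\beta$. These equations determine all the radii and all the values of $p$ as long as each $R$ and $b$ is positive.

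At time $t_0$ there is one gap, with $m=M_0$ and $p=p_0(t_0)$. Three kinds of events interrupt the evolution, and $p$ is continuous in every gap that survives an event.
\begin{itemize}
\item At time $t_i$ a shell is born with $R=r_0(t_i)$ and $b=b_i$. The new outermost gap has mass $M_i$. By \eqref{discdata} and \eqref{zeta}, the new shell has $\zeta=\zeta_0(t_i)$.
\item Shells which reach the same positive radius merge, and the gaps between them are deleted.
\item A shell which reaches $R=0$ is deleted together with everything inside it.
\end{itemize}
Only finitely many events can occur. We introduce $x$ and $A$ by
$$
x=-\int_r^{r_0(t)}\frac{dr'}{p(t,r')},\qquad A=\frac{q-2r_t}p,
$$
where $r=r(t,x)$ is the inverse of the first function. Let $\gamma_i(t)$ be the $x$ coordinate of the shell that contains the one born at $t_i$, and let $R_i(t)$ be its radius.

For $t\in[t_i,t_{i+1})$, the outermost gap has $m=M_i$ and $p=p_0(t)\exp(\int_{t_i}^t\beta-ih^2)$. Its values at $x=0$ are $A=(q-2r_0')/p$ and $a=m/(r_0^2p)-\kappa$. We choose $h=h_n$ so small that
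\begin{equation}\label{boundary}
|p-p_0|+|q-q_0|+|a-a_0|+|A+1|\le1/n\quad\text{for }x=0,\ t\in[1/n,n].
\end{equation}

\begin{prop}\label{exact}
As long as the evolution exists, $A$ and $\Phi$ are continuous in $x$, each shell moves with $\dot\gamma=(A-z)/2$, and \eqref{sys} holds with the measure $\sum e\,\delta_{\gamma(t)}dt$ and $v=\dot\gamma$. The sum is over distinct shells.
\end{prop}
\begin{proof}
In a gap, $p_x=0$ and $q_x=2m/r^2$. Differentiating $Ap=q-2r_t$ once and twice in $x$ gives $p_t=m/r^2-ap$ and $ra_x=-q_x$. Differentiating $pq=1-2m/r$ in $t$ then gives $q_t=aq-mA/r^2$.

At a shell, $2\dot R=q_\pm-(A_\pm-2\dot\gamma)p_\pm$. So $A_\pm=z+2\dot\gamma$ by \eqref{ode}. By \eqref{psource}, $\Phi=(r-m)/(r^2p)-\dot p/p$ in each gap, and the second equation of \eqref{ode} says that $\Phi_-=\Phi_+$. The jumps of $p$ and $q$ across $x=\gamma(t)$ are $-e$ and $-ze$, which produces the measures in \eqref{sys}. Events contribute nothing, since $r,p,q$ do not jump across the lines $t=\text{constant}$.
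\end{proof}

Thus \eqref{ode} is a form of Israel's equations for a dust shell, and $\mu$ is its rest mass.

\begin{lem}\label{averaging}
(i) Between events, $\dot z=(a_-+a_+)z$, $\mu$ is constant, and $\zeta$ and $zp_-^2$ are nondecreasing. Moreover,
\begin{equation}\label{zetadot}
\frac{\dot\zeta}\zeta=\frac{m_-}{R^2p_-}+\frac{m_+}{R^2p_+}.
\end{equation}
(ii) In a collision, $e$, $ze$ and $b$ are additive, and the new $z$ and $\zeta$ are convex combinations of the old ones. The incoming values of $z$ are nondecreasing from the inside out.
\end{lem}
\begin{proof}
By \eqref{directional}--\eqref{Wdef}, on the two sides of a shell
$$
\dot p_\pm=\frac{m_\pm}{R^2}-a_\pm p_\pm=-\Phi p_\pm+\frac{1+p_\pm q_\pm}{2R},\qquad \dot q_\pm-z\dot p_\pm=W_z(p_\pm,q_\pm).
$$
Subtract the two sides, and write $\bar p,\bar q$ for the means of the one-sided values. We find
$$
\dot z=2\Big(\Phi-\frac{\bar q}R\Big)z=(a_-+a_+)z,\qquad \frac{\dot e}e=-\Phi+\frac{\bar q+z\bar p}{2R},\qquad \frac{\dot R}R=\frac{\bar q-z\bar p}{2R}.
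$$
So $z$ stays positive, $\dot\mu=0$, and \eqref{zetadot} holds. Since $a_+-a_-=ze/R>0$, $zp_-^2$ increases too.

In a collision the differences of $p$, $q$, $\log p$ and $1/p$ telescope. This proves the first sentence of (ii), in view of \eqref{zeta}. Just before a gap closes, its inner boundary moves outward at least as fast as its outer boundary, in the sense of left limits. Both obey $2\dot R=q-zp$ with the same limiting $p$ and $q$, which orders the values of $z$.
\end{proof}

\subsection{Two estimates}
From now on we consider $t\le T\le n$. Positive constants $c,C$ depend only on $T$ and the data, and $C_\eta$ also depends on $\eta>0$.

\begin{prop}\label{bounds}
The evolution exists on all of $[1/n,n]$. For $t\le T$,
\begin{equation}\label{apriori}
p\ge c,\qquad 0\le m\le C,\qquad \zeta\ge c,\qquad \dot R\le CR,\qquad \frac d{dt}(Rb)\le CRb,
\end{equation}
where the derivatives are taken between events. On $\{r\ge\eta\}$ the quantities $|x|$, $p$, $|q|$, $|a|$, $|A|$, $z$ and $1/z$ are at most $C_\eta$.
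\end{prop}
\begin{proof}
1. We first prove the bounds on any interval of existence. The first holds because $p$ is smallest in the outermost gap. The second holds because each gap has one of the masses $M_i$. The third follows from Lemma \ref{averaging}.

2. Fix a shell and the gap on its inner side. Follow the outer boundary of this gap back to its birth time $t_i$, and along it consider
$$
H=2p_-\dot R=1-\frac{2m_-}R-zp_-^2.
$$
This boundary is the innermost shell in each of its collisions. By Lemma \ref{averaging}, $zp_-^2$ is nondecreasing along it, also through collisions. So $H$ jumps only downward, and $\dot H\le m_-H/(R^2p_-)$ between events. If $H>0$ now, it was therefore positive at all earlier times, and $R\ge r_0(t_i)$. As $\zeta_0(0)=1$ and $r_0(t)\ge ct$,
$$
H\le1-\zeta_0(t_i)\le Cr_0(t_i)\le CR.
$$
This proves $\dot R\le CR$.

3. By \eqref{zeta} and Lemma \ref{averaging}, $R\sinh(b/2)$ is nonincreasing between events. That is, $R\dot b\le-2\dot R\tanh(b/2)$. If $\dot R\le0$ this gives $\frac d{dt}(Rb)\le0$, and otherwise it gives $\frac d{dt}(Rb)\le\dot Rb\le CRb$. The quantity $Rb$ is additive in collisions and at most $Ch$ at birth. Hence $\sum Rb\le C$, and $p\le C\exp(C/\eta)$ where $r\ge\eta$.

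Every ancestor of a shell with $R\ge\eta$ had radius at least $\eta\exp(-CT)$. So $\zeta\le C_\eta$ by \eqref{zetadot} and Lemma \ref{averaging}(ii). The bounds on $x$, $q$ and $z^{\pm1}$ follow, and those on $a$ and $A$ come from \eqref{recover} and \eqref{boundary}.

4. At the end of a time interval without events, each $R$ has a limit because $R\exp(-Ct)$ is nonincreasing. The equations of the shells with positive limit form a closed system. Their values of $b$ are bounded above by step 3, and away from zero by \eqref{zeta} since $\mu$ is constant. So their variables have admissible limits. No shell returns to $\Sigma$, because there $\dot\gamma<A/2<0$. The evolution can therefore always be continued.
\end{proof}

The second estimate is the counterpart of the quantitative sticky particle property in \cite{Hynd}. As in that paper, the point is that collisions can only slow the growth of a gap.

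\begin{prop}\label{gap}
Let $n$ be large, depending on $T$ and $\eta$. If $t_{i+1}\le s\le t\le T$ and $R_{i+1}(t)\ge\eta$, then $i\ge1$, $\gamma_i$ has not been deleted by time $t$, and
$$
0\le\gamma_{i+1}(t)-\gamma_i(t)\le\exp(C_\eta(t-s))\,(\gamma_{i+1}(s)-\gamma_i(s)),\qquad \gamma_{i+1}(t)-\gamma_i(t)\le C_\eta h.
$$
\end{prop}
\begin{proof}
Up to time $t$ we have $R_{i+1}\ge2\eta'$, where $2\eta'=\eta\exp(-CT)$. In particular $r_0(t_{i+1})\ge2\eta'$, so $i\ge1$ for large $n$. We argue as long as $R_i\ge\eta'$ and the two shells have not merged. Let $z_i,z_{i+1}$ be their values of $z$, and set
$$
\ell=\gamma_{i+1}-\gamma_i,\qquad \lambda=\log(z_i/z_{i+1}).
$$
By Lemma \ref{averaging}(ii), $z_i$ can only jump down and $z_{i+1}$ can only jump up. A shell is born with $z=z_0+O(h)$, and near $\Sigma$ it has $-C_\eta\le\dot\gamma\le-1/8$. So $h/8\le\ell\le C_\eta h$ and $\lambda\le C_\eta h$ at time $t_{i+1}$.

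We have $a_x=-q_x/r\ge-2m/r^3$ as measures. Lemma \ref{averaging}(i) then gives $\dot\lambda\le C_\eta\ell$. Also
$$
\dot\ell=\tfrac12(z_i-z_{i+1})+O(\ell).
$$
Consequently $\omega=\lambda/\ell$ jumps only downward and satisfies
$$
\dot\omega\le C_\eta+C_\eta\omega-\omega^2/C_\eta\quad\text{when }\omega\ge0.
$$
It follows that $\omega\le C_\eta$, and so $\dot\ell\le C_\eta\ell$. This gives both estimates. It also gives $R_i\ge2\eta'-C_\eta h$, so $R_i$ never reaches $\eta'$.
\end{proof}

\subsection{A trajectory map}
We now mark the objects above with a superscript $n$. For $y\in(t_{i-1},t_i]$ and $t\ge t_i$, define
$$
X^n(y,t)=\gamma_i(t),\qquad R^n(y,t)=R_i(t).
$$
Before $t_i$ we set $X^n=0$ and $R^n=r_0(t)$, and after deletion we set $R^n=0$. Define $E^n(y,\cdot)$ and $F^n(y,\cdot)$ to be the continuous functions which equal $e/h$ and $ze/h$ at birth, and which have the same logarithmic derivatives as $e$ and $ze$ for the shell containing $y$. Since $e$ and $ze$ are additive in collisions,
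\begin{equation}\label{push}
e^n_t=X^n(t)_\#(E^n\,dy),\qquad z^ne^n_t=X^n(t)_\#(F^n\,dy),
\end{equation}
where $y$ ranges over the labels present at time $t$. As $z^n=A^n-2X^n_t$, this is the flow equation \eqref{flow}. By Lemma \ref{averaging} and Proposition \ref{bounds}, the functions $E^n,F^n,E^n_t,F^n_t$ are bounded by $C_\eta$ where $R^n\ge\eta$.

\section{Existence theory}
\subsection{Compactness}
\begin{lem}\label{compact}
Along a subsequence, $r^n$ and $A^n$ converge locally uniformly to locally Lipschitz functions $r$ and $A$ on a set $\cM$ as in Theorem \ref{existence}, and (i) and (ii) of that theorem hold. Moreover $p^n,q^n,a^n\to p,q,a$ in $L^1_{\rm loc}(\cM)$.
\end{lem}
\begin{proof}
Extend $r^n$ by zero to the left of its domain. By Proposition \ref{bounds}, $\max(r^n,\eta)$ is Lipschitz uniformly in $n$, for each $\eta$ and $T$. So a subsequence of $r^n$ converges locally uniformly on $\{t>0,\ x\le0\}$ to a continuous $r$. Let $\cM=\{r>0\}$. There $r$ is locally Lipschitz and $r_x\ge p_0(t)$. Hence the level curves $\{r=\eta\}$ are continuous graphs which converge locally uniformly as $\eta\to0$. Their limit is $\xi$.

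On compact subsets of $\cM$, the masses of the measures $e^n_t$ are bounded, because $p^n$ is. By \eqref{sys}, $p^n$ and $q^n$ have bounded variation in $x$ and are Lipschitz in $t$ with values in $L^1$, uniformly in $n$. So a subsequence converges in $L^1$ in $x$, locally uniformly in $t$, and the limits inherit these bounds. Now \eqref{recover} and \eqref{boundary} show that $\Phi^n$ and $A^n$ converge locally uniformly. Their limits satisfy \eqref{recover} with $\Phi|_\Sigma=a_0+q_0/r_0$ and $A|_\Sigma=-1$, so they are locally Lipschitz. Then $a^n=\Phi^n-q^n/r^n$ converges as well. The bound on $m$ follows from $M_i=m_0(t_i)+O(h)$.
\end{proof}

By Propositions \ref{bounds} and \ref{gap}, $\max(R^n,\eta)$ is uniformly Lipschitz in $(y,t)$ up to an error $C_\eta h$. So we may assume that $R^n$ converges locally uniformly to a continuous $R$. On $\{R>0\}$, the maps $X^n$ then converge locally uniformly to the locally Lipschitz map $X$ defined by $r(t,X)=R$. It is nondecreasing in $y$. Since $R(t,t)=r_0(t)$ and $R(y,t)\le r_0(y)\exp(CT)$, its trajectories cover $\cM$. Summing the estimate of Proposition \ref{gap} and passing to the limit gives
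\begin{equation}\label{sticky}
0\le X(y',t)-X(y,t)\le\exp(C_\eta(t-s))\,(X(y',s)-X(y,s))
\end{equation}
for $y\le y'\le s\le t\le T$ with $R(y,t)>\eta$.

\subsection{Generating an entropy solution}
\begin{proof}[Proof of Theorem \ref{existence}]
1. By \eqref{sticky}, trajectories which meet stay together. So
$$
v(t,X(y,t)):=\limsup_{k\to\infty}k\big(X(y,t+1/k)-X(y,t)\big)
$$
is well defined on $\cM$. It is Borel, as we may use the largest label $y\le t$ at each point. It satisfies $X_t=v(t,X)$ a.e., and \eqref{entropy} follows from \eqref{sticky}. The function $z=A-2v$ inherits the bounds of Proposition \ref{bounds}. Since $R\exp(-Ct)$ is nonincreasing, \eqref{center} holds for bounded $t$ wherever $r$ is differentiable. Thus condition (iv) of Definition \ref{soldef} holds with the sets $\cP=\cM\cap\{t\le T\}$.

2. Along a subsequence, $E^n,F^n$ and their $t$ derivatives converge weakly$^*$ on compact subsets of $\{R>0,\ t>y\}$. Call the limits $E,F,E_t,F_t$. Because $X^n$ converges uniformly on these sets,
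$$
E^nX^n_t=(E^nX^n)_t-E^n_tX^n\rightharpoonup EX_t,
$$
and likewise $F^nX^n_t\rightharpoonup FX_t$. These sequences are bounded, so the convergence is weak$^*$. Define $e=X(t)_\#(E\,dy)\,dt$ and $f=X(t)_\#(F\,dy)\,dt$. For $\varphi$ continuous with compact support in the interior of $\cM$, we test the four weak limits against $\varphi(t,X^n)$, which converges uniformly. Using \eqref{push} and $X_t=v(t,X)$, we get
$$
e^n\to e,\qquad v^ne^n\to ve,\qquad z^ne^n\to f,\qquad v^nz^ne^n\to vf.
$$
The identity $z^ne^n=A^ne^n-2v^ne^n$ gives $f=ze$. This is \eqref{flow}, if we set $E=F=0$ where $R=0$. With Lemma \ref{compact}, we can now pass to the limit in each term of \eqref{sys}.

3. It remains to check the initial conditions. Let $t$ range over a compact subset of $(0,\infty)$. In a fixed strip along $\Sigma$ we have $\dot\gamma_i\le-1/8$ for large $n$. So the shells in $[x,0]$ at time $t$ consist of shells born after $t-8|x|$. By \eqref{apriori}, their values of $b$ sum to $O(|x|+h)$. The adjacent gaps have masses $m_0(t)+O(|x|+h)$. By Lemma \ref{averaging}, these shells have $z=z_0(t)+O(|x|+h)$. In the limit, $p,m,z$ are within $O(|x|)$ of their initial values. The same then holds for $q$ and for $a=\Phi-q/r$.
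\end{proof}

\section{Uniqueness theory}
On the line, sticky dynamics is a differential inclusion on the cone of monotone maps \cite{NS,BGSW}, or equivalently a scalar conservation law \cite{BG}. Uniqueness under Oleinik's condition and an initial energy condition is proved in \cite{HW,HK}. We will show that every entropy solution of \eqref{ED} obeys an inclusion of this type. We then use a localized $L^1$ estimate in the manner of Kruzhkov.

\subsection{Lagrangian form of an entropy solution}
Fix any entropy solution. Let $X(y,\cdot)$ be its flow line from $(y,0)$, and put
$$
R=r(t,X),\qquad Z=A(t,X)-2X_t.
$$
By Section \ref{flowsect}, $X$ is locally Lipschitz, nondecreasing in $y$, and covers the domain. We call $y$ {\it exposed} at time $t$ if $X(\cdot,t)$ is not constant in any neighborhood of $y$. Such a label is exposed at all earlier times too.

With $\Phi$ and $A$ evaluated at $(t,X)$, and $m_0$ and $w_0$ at $y$, define $P$ and $\theta$ by the linear equations
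\begin{equation}\label{Ptheta}
P_t=-\Phi P+\frac{R-m_0}{R^2},\qquad \theta_t=-\Phi\theta+\frac{w_0}{R^2},\qquad P(y,y)=\theta(y,y)=p_0(y).
\end{equation}
Both are locally Lipschitz, and $\theta>0$.

\begin{lem}\label{represent}
For each $t$, all but countably many $x$ equal $X(y,t)$ for exactly one $y$ and satisfy $p(t,x)=P(y,t)$ and $m(t,x)=m_0(y)$. Moreover $P_y=-\beta\theta$. Hence $P>0$,
\begin{equation}\label{between}
p(t,X+)\le P\le p(t,X-)\quad\text{for }y<t,
\end{equation}
and for almost every $x$
\begin{equation}\label{pm}
p(t,x)=p_0(t)+\int_{\{X(t)>x\}}\beta\theta\,dy,\qquad m(t,x)=m_0(t)-\int_{\{X(t)>x\}}\beta w_0\,dy.
\end{equation}
\end{lem}
\begin{proof}
Flow lines which end at different points at time $t$ are disjoint. So for all but countably many $x$, the label $y$ is unique, $p(t,\cdot)$ is continuous at $x$, and the graph of $\gamma=X(y,\cdot)$ on $(y,t)$ is $e$-null.

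Let $k_\epsilon^+$ and $k_\epsilon^-$ be mollifiers supported in $(0,\epsilon)$ and $(-\epsilon,0)$. By \eqref{directional}, the derivative in $s$ of $\int k_\epsilon^\pm(x'-\gamma(s))\,p(s,x')\,dx'$ is the corresponding average of $m/r^2-ap$, plus
$$
J_\epsilon^\pm(s)=\int k_\epsilon^\pm(x'-\gamma)\,(v-\dot\gamma)\,de_s(x').
$$
By \eqref{entropy}, $v-\dot\gamma\le C\epsilon$ in $J^+_\epsilon$. So the positive part of its integrand contributes at most $Ce_s((\gamma,\gamma+\epsilon))$, which tends to zero boundedly. The same is true of the negative part in $J_\epsilon^-$. As the graph is $e$-null, the left and right traces of $p$ and $q$ agree for a.e.\ $s$. Thus $J_\epsilon^+-J_\epsilon^-\to0$ in distributions. It follows that $\int k_\epsilon^\pm|v-\dot\gamma|\,de_s\to0$ in $L^1_{\rm loc}(ds)$.

Consequently all of \eqref{directional} holds along $\gamma$, with $\nu=\dot\gamma$ and without the terms containing $e$. These equations give $\frac d{ds}m=0$. By \eqref{psource} and the initial conditions, $m=m_0(y)$ and $p=P$ along $\gamma$. This proves the first claim.

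In particular, $p=P$ and $m=m_0$ a.e.\ on $\{X_y>0\}$. So almost everywhere
\begin{equation}\label{Ry}
R_y=PX_y,\qquad \partial_y[\Phi(t,X)]=-\frac{1-2m_0/R}{R^2}X_y.
\end{equation}
When we differentiate the equation for $P$ in $y$, the terms with $X_y$ cancel. What remains is $(P_y)_t=-\Phi P_y-\beta w_0/R^2$. At $t=y$ we have $P_y=p_0'-P_t=-\beta p_0$ by \eqref{constraints}. Hence $P_y=-\beta\theta$, and the remaining claims follow.
\end{proof}

We now define
$$
Q=\frac{1-2m_0/R}P,\qquad V=\frac12\Big(A+\frac QP\Big)-\frac{w_0}{RP\theta},\qquad \Lambda=Q-ZP-2R_t.
$$
The function $V$ is continuous, and $V(y,y)=-(1+z_0(y))/2$ is the initial velocity. The next lemma says that the dust moves with velocity $V$ except for a contact force $\Lambda$, which has a sign.

\begin{lem}\label{multiplier}
For almost every $t$, $\Lambda(\cdot,t)$ has a locally Lipschitz representative with
$$
\Lambda_y=2\beta\theta(V-X_t),\qquad \Lambda\ge0,\qquad \Lambda=0\ \text{at exposed labels}.
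$$
\end{lem}
\begin{proof}
1. Write $\Lambda=Q-AP+2(PX_t-R_t)$. By \eqref{Ry}, in distributions
$$
(PX_t-R_t)_y=(PX_y-R_y)_t+P_yX_t-P_tX_y=-\beta\theta X_t-P_tX_y.
$$
Also $(Q-AP)_y=2\beta\theta V+2(m_0/R^2-aP)X_y$. Almost everywhere on $\{X_y>0\}$ we have $p=P$ and $q=Q$, so $P_t=m_0/R^2-aP$ there by \eqref{psource}. This gives the formula for $\Lambda_y$. At almost all of these points $r$ is differentiable and $2R_t=q-Zp$, so $\Lambda=0$. Each neighborhood of an exposed label meets $\{X_y>0\}$ in positive measure, which proves the last claim.

2. To find the sign, fix $y$ and a compact piece of its flow line with $t>y$. Let $p^\epsilon,q^\epsilon,e^\epsilon$ be mollifications in $(t,x)$, so that $e^\epsilon\le C/\epsilon$. Fix a point near the flow line and a bounded speed $\nu$. Let $A_*$ be the value of $A$ at that point, and $Z'=A_*-2\nu$. By \eqref{directional}, the coefficient of $e$ in $\partial_\nu q-Z'\partial_\nu p$ is
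$$
(v-\nu)(z-Z')=(v-\nu)\big(A-A_*-2(v-\nu)\big)\le\tfrac18(A-A_*)^2.
$$
This is at most $C\epsilon^2$ within distance $\epsilon$ of the point. Using \eqref{Wdef} and Jensen's inequality, we obtain at that point
\begin{equation}\label{jensen}
\partial_\nu q^\epsilon-Z'\partial_\nu p^\epsilon\le W_{Z'}(p^\epsilon,q^\epsilon)+C\epsilon.
\end{equation}

3. Define $d_\epsilon(t)$ by
$$
p^\epsilon(t,X+d_\epsilon)-d_\epsilon=P.
$$
The left side is strictly decreasing in $d_\epsilon$. By \eqref{between}, there is a solution for small $\epsilon$, and $d_\epsilon\to0$ uniformly. Differentiating gives $(1+e^\epsilon)\dot d_\epsilon=p^\epsilon_t-e^\epsilon X_t-P_t$. As $|p^\epsilon_t|\le C(1+e^\epsilon)$, the functions $\dot d_\epsilon$ are bounded and tend to zero weakly$^*$.

Set $q_\epsilon(t)=q^\epsilon(t,X+d_\epsilon)$. Each limit point of $q_\epsilon(t)$ equals $2\pi_1+AP$ for a supergradient $(\pi_1,P)$ of $r$ at $(t,X)$. So \eqref{chain} shows that $q_\epsilon\to2R_t+ZP=Q-\Lambda$ for a.e.\ $t$. We apply \eqref{jensen} with $\nu=X_t+\dot d_\epsilon$, for which $Z'=Z-2\dot d_\epsilon+o(1)$. This gives
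$$
\dot q_\epsilon\le(Z-2\dot d_\epsilon)(P_t+\dot d_\epsilon)+W_{Z-2\dot d_\epsilon}(P,q_\epsilon)+o(1).
$$
We discard the term $-2\dot d_\epsilon^2$. The other terms containing $\dot d_\epsilon$ tend to zero weakly. Therefore
$$
(Q-\Lambda)_t\le ZP_t+W_Z(P,Q-\Lambda)
$$
in distributions. On the other hand, differentiating $PQ=1-2m_0/R$, with $2R_t=Q-ZP-\Lambda$ and $P_t=-\Phi P+(1+PQ)/2R$, gives
$$
Q_t=ZP_t+W_Z(P,Q)-\frac{m_0}{R^2P}\Lambda.
$$
Hence $\Lambda_t\ge-C|\Lambda|$, with $C$ bounded up to $t=y$. Since $p$ and $q$ are continuous at $\Sigma$, $\Lambda\to0$ as $t\downarrow y$. An integrating factor now shows that $\Lambda\ge0$.
\end{proof}

\subsection{Comparing two solutions}
We use the notation above for the solution on $\cM$, and add tildes for a second entropy solution on $\cU$. Let $S$ be the support of the measure $\beta\,dy$. We call $(t,x)\in\cM\cap\cU$ {\it good} if
$$
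(X,P,\theta)(y,t)=(\tilde X,\tilde P,\tilde\theta)(y,t)
$$
for every $y\in S$ with $X(y,t)>x$ or $\tilde X(y,t)>x$. Points of $\Sigma$ are good, and so are points to the right of a good point. A point of $\cM\cap\cU$ which is a limit of earlier good points is good. By \eqref{pm} and \eqref{recover}, $(A,r)=(\tilde A,\tilde r)$ at good points. We write $v^*$ for the larger of the essential upper limits of $v$ and $\tilde v$.

\begin{lem}\label{local}
Suppose $(t_*,x_*)$ is good and $v^*(t_*,x_*)<\nu<A(t_*,x_*)/2$. Let $\chi(t)=x_*+\nu(t-t_*)$. Then $(t,\chi(t))$ is good for all $t\ge t_*$ close to $t_*$.
\end{lem}
\begin{proof}
1. For a short time, flow lines of either solution can cross $\chi$ only from right to left. We claim that, for a short time,
\begin{equation}\label{outflow}
\tilde V(y,t)<\nu\quad\text{whenever }y\in S\text{ and }X(y,t)\le\chi(t)<\tilde X(y,t).
\end{equation}
If $x_*=0$, such labels satisfy $y\ge t_*$. The claim then follows by continuity from $\tilde V(t_*,t_*)=v^*(t_*,0)$.

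If $x_*<0$, goodness implies that such labels satisfy $0<\tilde X(y,t_*)-x_*\le C(t-t_*)$. So they lie just to the right of the largest label $y_*$ with $\tilde X(y_*,t_*)=x_*$. There is nothing to prove unless $S$ accumulates at $y_*$ from the right. In that case, choose labels $y_k\downarrow y_*$ which are exposed for $\tilde X$ at time $t_*$. Then $\int_{y_*}^{y_k}\beta>0$, and Lemma \ref{multiplier} gives
$$
\int_{y_*}^{y_k}\beta\tilde\theta\,(\tilde V-\tilde X_t)\,dy=0
$$
at almost all times shortly before $t_*$. By continuity, $\tilde V(y_*,t_*)\le v^*(t_*,x_*)$, and \eqref{outflow} follows. The same statement holds with the two solutions exchanged.

2. Let $Y=\max(X,\chi)$, with $Y=\chi$ if the flow line has ended, and define $\tilde Y$ likewise. Put $B_t=\{y:X>\chi,\ \tilde X>\chi\}$ and
$$
D(t)=\int\beta\big[\tilde\theta(\tilde Y-Y)^++\theta(Y-\tilde Y)^+\big]dy+\int_{B_t}\beta\big(|P-\tilde P|+|\theta-\tilde\theta|\big)dy.
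$$
Then $D(t_*)=0$. The flow lines to the right of $\chi$ have their pasts in a compact set. So $R,P,\theta$ are bounded above and away from zero on them. By \eqref{pm},
$$
\int_{\chi(t)}^0\big(|p-\tilde p|+|m-\tilde m|\big)dx\le CD(t).
$$
Then \eqref{recover} gives $|r-\tilde r|+|\Phi-\tilde\Phi|+|A-\tilde A|\le CD$ on $[\chi(t),0]$. In view of \eqref{Ptheta}, on $B_t$ we have
\begin{equation}\label{diffs}
|(P-\tilde P)_t|+|(\theta-\tilde\theta)_t|+|V-\tilde V|\le C\big(|X-\tilde X|+|P-\tilde P|+|\theta-\tilde\theta|+D\big).
\end{equation}
Labels enter $B_t$ only at $y=t$, where the differences vanish. Hence the second integral in $D(t)$ is at most $C\int_{t_*}^tD$.

3. Take a time at which Lemma \ref{multiplier} applies to both solutions. Let $(y_1,y_3)$ be a component of $\{\tilde Y>Y\}$, so that $Y=\tilde Y$ at both ends. Choose $y_2\in[y_1,y_3]$ with $Y=\chi$ on $(y_1,y_2)$ and $Y>\chi$ on $(y_2,y_3)$. Since $Y$ and $\tilde Y$ are nondecreasing, $y_1$ is exposed for $\tilde X$. For the same reason $y_3$ is exposed for $X$ if $y_2<y_3$. Lemma \ref{multiplier} therefore gives
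$$
\int_{y_1}^{y_3}\beta\tilde\theta(\tilde V-\tilde X_t)\,dy\ge0,\qquad \int_{y_2}^{y_3}\beta\theta(V-X_t)\,dy\le0.
$$
Consequently
$$
\int_{y_1}^{y_3}\beta\tilde\theta(\tilde Y-Y)_t\,dy\le\int_{y_1}^{y_2}\beta\tilde\theta(\tilde V-\nu)\,dy+\int_{y_2}^{y_3}\beta\big[\tilde\theta(\tilde V-X_t)-\theta(V-X_t)\big]dy.
$$
The first term on the right is nonpositive by \eqref{outflow}. The second is an integral over part of $B_t$, and its sum over all components is at most $CD$ by \eqref{diffs}. The set $\{Y>\tilde Y\}$ is handled in the same way. The terms containing $\theta_t$ and $\tilde\theta_t$ are also at most $CD$. Altogether $D(t)\le C\int_{t_*}^tD$, so $D=0$. The lemma follows by continuity in $y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{uniqueness}]
Let $\cP\subset\cU$ be as in Definition \ref{soldef}(iv). We may assume that $t$ is bounded on $\cP$. Let $C$ be a constant in \eqref{center} for both solutions. It suffices to show that for each $\eta>0$ all points of the compact set
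$$
K=\{(t,x)\in\cP:\tilde r(t,x)\ge\eta\exp((C+1)t)\}
$$
are good. Indeed, the metrics then agree on $\cU$, and \eqref{sys} determines $e$ and $ve$.

Suppose not, and let $t_*$ be the infimum of the times of the bad points of $K$. The slice of $K$ at time $t_*$ is an interval $[x_*,0]$. Backward flow lines stay in $K$, so each point of this slice is on $\Sigma$ or is a limit of earlier good points. At those points $r=\tilde r\ge\eta$, so the limit lies in $\cM$ and is good. Hence there are bad points of $K$ at times $s_k\downarrow t_*$.

Apply Lemma \ref{local} at $(t_*,x_*)$ with $\nu$ close to $v^*$. For large $k$ the bad points lie to the left of $\chi$, and therefore $(s_k,\chi(s_k))\in K$. We distinguish two cases.

Suppose $\tilde r(t_*,x_*)=\eta\exp((C+1)t_*)$. We have $r=\tilde r$ along $\chi$, so we may use \eqref{super} for whichever solution attains $v^*$. It gives
$$
\tilde r(s_k,\chi(s_k))\le\tilde r(t_*,x_*)\big(1+(C+\tfrac12)(s_k-t_*)\big)
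$$
for large $k$, provided $\nu$ is close enough to $v^*$. This contradicts $(s_k,\chi(s_k))\in K$.

Suppose instead that $\tilde r(t_*,x_*)>\eta\exp((C+1)t_*)$. Go backward from $(s_k,\chi(s_k))$ along a line with slope in $(\nu,A(t_*,x_*)/2)$. For large $k$ this segment is timelike and stays in $K$. It reaches time $t_*$ to the left of $x_*$, which is again a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{classical}]
(i) By global hyperbolicity, each noncentral sphere of the development lies on exactly one ingoing radial null geodesic from $\Sigma$ that has not yet met the center. Null geodesics of the two-dimensional quotient have no focal points. So $(t,x)$ are smooth global coordinates on $\{r>0\}$, in which the metric has the form \eqref{metric}. Conditions (i)--(iii) of Definition \ref{soldef} hold by smoothness.

For (iv), let $\cP$ be the causal past of a sphere. It is compact once the center is included. Near it $z$ is bounded, and $u(r)=O(r)$ because $u$ is smooth and rotationally invariant. Thus $r_t+vr_x=\sqrt z\,u(r)\le Cr$. Now apply Theorem \ref{uniqueness}.

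(ii) Along the curve, $dt\ge0$ and $2\,dx\le A\,dt$. Also $p>0$ and $q\le1/p_0(t)\le C$. By \eqref{chain}, applied with any parameter on the curve, $r-Ct$ is nonincreasing. So $r$ has a limit, which is positive, and the curve stays in a compact set. Then $x-Ct$ is nonincreasing for a suitable $C$, so $t$ and $x$ converge. The angular length element $ds$ satisfies $r^2ds^2\le dt\,(A\,dt-2\,dx)$. By the Cauchy--Schwarz inequality the angular length is finite, and the curve has an endpoint.
\end{proof}

\appendix
\section{Reduction of the Einstein equations}
Write $g=\bar g+r^2\sigma$. Let $\nabla$, $\Box$ and $\mathcal K$ be the connection, wave operator and Gauss curvature of $\bar g$. Then $|\nabla r|^2=pq=1-2m/r$, and the warped product formula is
$$
G(g)=-\frac2r\nabla^2r+\Big(\frac2r\Box r-\frac{2m}{r^3}\Big)\bar g+r^2\Big(\frac{\Box r}r-\mathcal K\Big)\sigma.
$$
Both sides are linear in the second derivatives of $(A,r)$ and at most quadratic in the first derivatives, with coefficients depending smoothly on $(A,r)$. By mollification, the formula therefore holds in distributions for locally Lipschitz $A$ and $r$.

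For $\bar g=-A\,dt^2+2\,dt\,dx$ we have $\Box r=q_x$ and $\mathcal K=-a_x$. So the angular part of \eqref{ED} is $ra_x=-q_x$. Next, $\bar g+u\otimes u=z^{-1}(dx-v\,dt)^2$. After eliminating $\Box r$ by a trace, the remaining part of \eqref{ED} becomes
\begin{equation}\label{hess}
\nabla^2r=\frac m{r^2}\,\bar g-e\,(dx-v\,dt)^2.
\end{equation}
The nonzero Christoffel symbols are $\Gamma^t_{tt}=a$, $\Gamma^x_{tt}=aA-A_t/2$ and $\Gamma^x_{tx}=-a$. With $L=2\partial_t+A\partial_x$, the values of $\nabla^2r$ on the pairs $(\partial_x,\partial_x)$, $(\partial_t,\partial_x)$, $(\partial_x,L)$ and $(\partial_t,L)$ are
$$
p_x,\qquad p_t+ap,\qquad q_x,\qquad q_t-aq.
$$
Hence \eqref{hess} is equivalent to the first four equations of \eqref{sys}.

\end{document}
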